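\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\tv}{{\textsc{tv}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\arc}{arc}

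\begin{document}

\title{Polynomial mixing of critical 2D random cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $q\in(1,4]$, Glauber dynamics for the critical random cluster (FK) model on $(\Z/n\Z)^2$ mixes in time $n^{O(1)}$. Except at $q=2,3$, the best previous bound was $n^{O(\log n)}$, due to Gheissari and Lubetzky. Our bound is uniform in $p$, and off criticality it improves to $|p-p_c|^{-O(1)}\log n$. Polynomial mixing also holds on boxes with free, wired or typical boundary conditions. The main step shows that the two sides of a partly revealed annulus are independent up to a random factor whose moments are bounded uniformly in the scale.
\end{abstract}

\maketitle

\section{Introduction}

For a finite graph $G=(V,E)$ and parameters $p\in(0,1)$ and $q\geq1$, the random cluster (FK) model gives a set of edges $\omega\subset E$ the probability
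\[
\pi_{G,p,q}(\omega)\propto p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{k(\omega)}\,,
\]
in which $k(\omega)$ counts the clusters of $(V,\omega)$. It is bond percolation when $q=1$, and it encodes the Ising and Potts models at larger integers $q$; see~\cite{Gr}. On $\Z^2$ it has a phase transition at $p_c=\sqrt q/(1+\sqrt q)$~\cite{BD}, which is continuous for $q\leq4$~\cite{DST} and discontinuous for $q>4$~\cite{DGHMT}.

Our subject is heat-bath Glauber dynamics, in which each edge is resampled at rate one from its conditional law given the others. Its mixing time $\tmix$ on the $n\times n$ torus should reflect the phase transition. For fixed $p\neq p_c$ it has order $\log n$~\cite{BS,GS}, and at $p=p_c$ with $q>4$ it is exponential in $n$~\cite{GLPotts}. In the remaining case, $p=p_c$ and $1<q\leq4$, it has been conjectured to be polynomial in $n$ (see~\cite{GL}).

Lubetzky and Sly~\cite{LS} proved polynomial mixing for the critical Ising model, and Gheissari and Lubetzky~\cite{GLPotts} did so for the 3-state Potts model. Ullrich's comparison inequalities~\cite{Ul13,Ul14} transfer these bounds to the FK dynamics at $q=2,3$. At $q=2$ the FK dynamics in fact mixes in polynomial time on every graph~\cite{GJ}. The proofs in~\cite{LS,GLPotts} use the spin representation, which needs integer $q$, as well as crossing estimates up to the boundary, which are expected to fail at $q=4$. For all other $q\in(1,4]$, the best bound we know of is $\tmix\leq n^{O(\log n)}$, the main theorem of Gheissari and Lubetzky~\cite{GL}.

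We prove the conjectured upper bound for the whole range of $q$, in a form that interpolates between the critical and off-critical regimes.

\begin{maintheorem}\label{thm:torus}
For every $q\in(1,4]$ there is $C=C(q)$ such that, for all $n\geq3$ and $p\in(0,1)$, the FK Glauber dynamics on $(\Z/n\Z)^2$ satisfies
\[
\tmix\leq C\,\big(n\wedge|p-p_c|^{-1}\big)^{C}\log n\,.
\]
In particular, $\tmix\leq n^{O(1)}$ at $p=p_c$.
\end{maintheorem}

For $q>2$ a power of $n$ is also necessary. This follows from a test function argument of Li--Sokal type~\cite{LiSo} and the critical exponents computed in the recent preprints~\cite{Pei,CDH}, which we use for this purpose only.

\begin{corollary}\label{cor:power}
Let $q\in(2,4]$ and $z_0=4-3\pi/\arccos(-\sqrt q/2)>0$. On $(\Z/n\Z)^2$ at $p=p_c$,
\[
n^{z_0-o(1)}\leq\tmix\leq n^{O(1)}\,.
\]
\end{corollary}

A boundary condition on a rectangle is a partition of its boundary vertices into classes, each of which is wired together. Following~\cite{GL}, a \emph{bridge} over a boundary edge $e$ is a class that has vertices both before and after $e$ along the side containing $e$. A boundary condition is \emph{realizable} if some configuration outside the rectangle in $\Z^2$ induces it.

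\begin{maintheorem}\label{thm:box}
For every $q\in(1,4]$ and $\alpha\in(0,1]$ there is $C=C(q,\alpha)$ such that the following holds for all $p\in(0,1)$, on every rectangle $[0,n]\times[0,n']$ with $2\vee\alpha n\leq n'\leq n$.
\begin{enumerate}[(i)]
\item If the boundary condition has at most $b$ bridges over each edge, and at most $b$ classes that are not contained in one side, then $\tmix\leq n^Ce^{Cb}$.
\item For every realizable boundary condition, $\tmix\leq n^{C\log n}$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
With $b=O(\log n)$, part (i) gives polynomial mixing for the entire class of ``typical'' boundary conditions for which~\cite{GL} obtained $n^{O(\log n)}$. This class includes the free and wired ones. Arbitrary realizable boundary conditions were treated for fixed $p\neq p_c$ by Blanca, Gheissari and Vigoda~\cite{BGV}, who proved a polynomial bound there. They also showed that non-realizable ones can cause stretched exponential mixing times at small $p$.
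\end{remark}

\begin{remark}
By~\cite{Ul14}, Theorem~\ref{thm:torus} implies that Swendsen--Wang dynamics for the critical 4-state Potts model on the torus mixes in polynomial time. The bound in~\cite{GLPotts} was quasi-polynomial.
\end{remark}

\begin{remark}
We do not identify the dynamical exponent, and we prove no power-law lower bound for $q\leq2$. We also leave open whether the bound in Theorem~\ref{thm:box}(ii) can be made polynomial.
\end{remark}

\subsection{Main techniques}

\subsubsection{Decoupling at constant cost}
As in~\cite{LS,GLPotts,GL}, we repeatedly split a region into two overlapping parts and pay for the dependence across the overlap. There are $O(\log n)$ scales, so each may cost only a constant factor. In~\cite{GL} the two parts are separated by a dual path with prescribed endpoints on the boundary of the region. Such a path has polynomially small probability, and there are typically of order $\log n$ bridges over its endpoints. Both effects cost a power of $n$ at each scale.

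We let the configuration outside the region choose the endpoints. Call a box centered on the boundary of the region \emph{good} if, given that configuration, it is surrounded by a dual circuit with probability bounded below. The circuit runs partly outside the region, so it already blocks all the short bridges. Monotonicity and the RSW estimate in the bulk show that a box is good with probability bounded below, also at $q=4$. Among $k$ disjoint boxes of relative size $1/k$, one is therefore good except with probability $e^{-ck}$, while using it costs about $k^{O(1)}$. Consequently the cost of a split has bounded moments of all orders (Proposition~\ref{prop:ring}). The costs at different scales can be read off from essentially disjoint sets of edges, so their product has a polynomial second moment.

The original boundary condition is not random, and needs another argument. We sweep a corridor of Whitney squares across the rectangle. This costs a polynomial factor, but only once.

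\subsubsection{From typical to worst-case initial states}
Since the costs are random, the recursion yields a weak Poincar\'e inequality in the sense of~\cite{Lig,RW}, which gives mixing only from warm starts. Such inequalities have been chained along sequences of measures in~\cite{EEGP,HMRW}. Ganguly and Gheissari~\cite{GG} recently combined this with censoring to obtain worst-case mixing, in their proof of a polynomial bound for the low-temperature Ising model with plus boundary. We use the same principle, with the simulated annealing scheme of~\cite{HMRW} and monotonicity in $p$ in place of censoring. For this reason all our estimates are uniform in $p$. The off-critical part of Theorem~\ref{thm:torus} then follows from the recursion of Martinelli and Olivieri~\cite{MO}, which was adapted to the FK model in~\cite{GS}.

\section{Preliminaries}

Fix $q\in(1,4]$ and $\alpha\in(0,1]$. The constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $q$ and $\alpha$ and may change from line to line. Graphs may have loops and multiple edges. For a set of edges $A$, we write $V(A)$ for its endpoints and $\omega_A$ for the restriction of $\omega\in\{0,1\}^E$. The all-closed and all-open configurations are denoted $0$ and $1$, and $\mu[f]$ is the expectation of $f$ under $\mu$.

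\subsection{The FK model}
See~\cite{Gr} for the standard facts recalled here.

\subsubsection*{Boundary conditions}
Let $\Lambda=[0,n]\times[0,n']$ for integers $2\vee\alpha n\leq n'\leq n$. We write $\partial\Lambda$ both for its boundary and for the set of vertices on it. Let $E$ consist of the edges of $\Z^2$ in $\Lambda$, where any of the edges lying along $\partial\Lambda$ may be omitted. For a partition $\xi$ of $\partial\Lambda$, let $\pi=\pi^\xi_\Lambda$ be the FK measure on $E$ with each class of $\xi$ identified to a single vertex. Equivalently, join the vertices within each class by extra edges, called \emph{links}, and condition the FK measure on the enlarged graph on all links being open.

The free boundary condition $\xi=0$ has only singletons, and the wired one $\xi=1$ has one class. The torus is obtained by taking $n'=n$, omitting the edges along the top and right sides, and identifying opposite boundary vertices.

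\subsubsection*{Monotonicity}
Conditioning an FK measure on some edges gives the FK measure on the graph in which the open ones are contracted and the closed ones deleted. FK measures satisfy the lattice condition $\mu(\omega\vee\omega')\mu(\omega\wedge\omega')\geq\mu(\omega)\mu(\omega')$, and so do their marginals~\cite{KR}. They satisfy the FKG inequality, and increase stochastically with $p$, with the boundary condition, and with the states of the edges conditioned on.

\subsubsection*{Planar notation and duality}
Distances are measured in $\ell^\infty$, and $U_r(x)=x+[-r,r]^2$ for $x\in\R^2$. A subset of the plane also stands for the set of edges whose midpoints it contains. An edge and its dual have the same midpoint, so this convention applies to both lattices. Paths and clusters are regarded as unions of segments. For a box $U$, let $\pi^0_U$ be the FK measure on its edges, and let $\pi^1_U$ be the one in which all vertices incident to an edge outside $U$ are wired.

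A dual edge is open in $\omega^*$ when its primal edge is closed. If $\omega$ is an FK configuration on a planar graph, then $\omega^*$ is one on the dual graph, with $pp^*=q(1-p)(1-p^*)$. The dual of $\pi_U^0$ is the wired measure on the dual edges of $U$. Set
\[
(\hat\omega,\hat p)=(\omega,p)\quad\text{if }p\leq p_c\,,\qquad(\hat\omega,\hat p)=(\omega^*,p^*)\quad\text{if }p>p_c\,,
\]
so that $\hat p\leq p_c$. Let $\hat\pi_U$ be the wired measure on $U$ with parameter $\hat p$, on the lattice that carries $\hat\omega$. A set is \emph{in the bulk} if it lies in $\Lambda$ at distance at least $2$ from $\partial\Lambda$. For every $\xi$, every box $U$ in the bulk and every $F\subset U$,
\begin{equation}\label{eq:dom}
\pi\big(\hat\omega_U\in\cdot\mid\omega_{F\cup U^c}\big)\preceq\hat\pi_U\big(\cdot\mid\hat\omega_F\big)\,.
\end{equation}
Indeed, the conditional law of $\omega_U$ lies between $\pi_U^0(\cdot\mid\omega_F)$ and $\pi_U^1(\cdot\mid\omega_F)$, and for $p>p_c$ we dualize the lower bound. When $\xi=0$, moreover, $\hat\omega$ is itself an FK configuration on a planar graph $\hat G$, which is $(\Lambda\cap\Z^2,E)$ or its dual.

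\subsubsection*{The RSW estimate}
For $r\geq1$, let $N(x,r)$ be the number of clusters of $\hat\omega_{U_{3r}(x)}$ that meet both $U_r(x)$ and $\partial U_{2r}(x)$. The event $\{N(x,r)=0\}$ is decreasing in $\hat\omega$. Our upper bounds use $q\leq4$ only through the following result.

\begin{theorem}[{\cite[Theorems 2 and 3]{DST}}]\label{thm:rsw}
There is $\theta=\theta(q)>0$ such that, for all $p\in(0,1)$, $x\in\R^2$ and $r\geq1$,
\[
\hat\pi_{U_{3r}(x)}\big(N(x,r)=0\big)\geq\theta\,.
\]
\end{theorem}

For $\hat p=p_c$ and large $r$, this is the bound on dual circuits in an annulus that follows from property P5 of~\cite{DST}, duality and FKG. Bounded $r$ is covered by closing all edges, and $\hat p<p_c$ by monotonicity.

We combine local estimates by means of the following fact. It follows from H\"older's inequality across the families and successive conditioning within each family.

\begin{fact}\label{fact:holder}
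Suppose the edge sets $S_1,\ldots,S_m$ can be divided into $s$ families of pairwise disjoint sets. Let $Y_i\geq0$ depend only on $\omega_{S_i}$ and satisfy $\pi[Y_i^s\mid\omega_{S_i^c}]\leq K$, where $K\geq1$. Then $\pi[\prod_iY_i\mid\omega_{(\bigcup_iS_i)^c}]\leq K^m$.
\end{fact}

\subsection{Markov chain mixing times}
Let $P_t$ be the semigroup of the dynamics, and put
\[
d_\tv(t)=\max_\omega\|P_t(\omega,\cdot)-\pi\|_\tv\,,\qquad\tmix=\inf\{t:d_\tv(t)\leq\tfrac14\}\,.
\]
Then $d_\tv(k\,\tmix)\leq2^{-k}$ for integers $k\geq1$; see~\cite{LP}.

\subsubsection*{The grand coupling}
An update opens an edge with probability $p$ if its endpoints are otherwise connected, and with probability $p/(p+q(1-p))$ if not. Using the same clocks and uniform variables for all chains gives a coupling that is monotone in the initial state, in the boundary condition and in $p$. If $X^1_t$ and $X^0_t$ are the chains started from $1$ and $0$, then
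\begin{equation}\label{eq:psi}
d_\tv(t)\leq|E|\,\psi(t)\,,\qquad\text{where}\quad\psi(t)=\max_e\big(\P(X^1_t(e)=1)-\P(X^0_t(e)=1)\big)\,.
\end{equation}

\subsubsection*{The Dirichlet form}
Write $\Var_Sf=\Var_\pi(f\mid\omega_{S^c})$ and $\cE(f)=\sum_{e\in E}\pi[\Var_{\{e\}}f]$. Then $\frac{d}{dt}\Var_\pi(P_tf)=-2\cE(P_tf)$, and for non-constant $f$,
\begin{equation}\label{eq:test}
\tmix\geq(\log2)\Var_\pi(f)/\cE(f)\,.
\end{equation}

\section{Equilibrium estimates}

\subsection{Cross-ratios and barriers}
We measure dependence as follows.

\begin{definition}
Let $\mu$ be a measure with full support, let $A,B$ be disjoint sets of edges, and write $\mu(a,b)=\mu(\omega_A=a,\,\omega_B=b)$. The \emph{cross-ratio} of $A$ and $B$ is
\[
\chi_\mu(A,B)=\max_{a,a',b,b'}\frac{\mu(a,b)\,\mu(a',b')}{\mu(a,b')\,\mu(a',b)}\,.
\]
\end{definition}

This is unchanged when $\omega$ is replaced by $\omega^*$, and it equals $1$ if $A$ or $B$ is empty.

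\begin{lemma}\label{lem:chi}
The cross-ratio $\chi=\chi_\mu(A,B)$ has the following properties.
\begin{enumerate}[(i)]
\item The ratio $\mu(a,b)/\big(\mu(\omega_A=a)\mu(\omega_B=b)\big)$ lies in $[\chi^{-1},\chi]$.
\item $\chi$ does not increase if we remove edges from $A$ and $B$ and condition on any of the removed edges.
\item Reweighting $\mu$ by a function with values in $[1,K]$ changes $\chi$ by a factor of at most $K^2$.
\item If $\mu$ is an FK measure, then $\displaystyle\chi=\frac{\mu(1,1)\,\mu(0,0)}{\mu(1,0)\,\mu(0,1)}\leq q^{2|A|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (i) and (ii) follow by summing the inequalities $\mu(a,b)\mu(a',b')\leq\chi\,\mu(a,b')\mu(a',b)$, and (iii) is immediate. For (iv), let $h(a,b)=\log\frac{\mu(a,b)\mu(0,0)}{\mu(a,0)\mu(0,b)}$. By the lattice condition, $h$ is nonnegative and increasing in each variable, and $h(1,b)-h(a',b)$ is increasing in $b$. Hence
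\[
h(a,b)-h(a',b)\leq h(1,1)-h(a',1)\qquad\text{and}\qquad h(a',b')-h(a,b')\leq h(a',1)\,.
\]
Adding these gives $\log\chi=h(1,1)$. The last bound follows from (iii), since closing $A$ changes $k(\omega)$ by at most $|A|$.
\end{proof}

The next lemma is the usual decoupling by closed edges, with a set of exceptional vertices through which connections are allowed.

\begin{lemma}\label{lem:barrier}
Let $\mu$ be the FK measure on a graph with edge set $A\sqcup D\sqcup B$, and let $W$ be a set of vertices. Let $\cB$ be the event that every open path in $D$ from $V(A)$ to $V(B)$, including those of length zero, visits $W$. Then
\[
\chi_\mu(A,B)\leq q^{3|W|}\big/\mu(\cB\mid\omega_{A\cup B}=1)\,.
\]
\end{lemma}

\begin{proof}
Identifying $W$ to one vertex changes $\chi$ by a factor of at most $q^{2|W|}$, and the probability of $\cB$ by a factor of at most $q^{|W|}$. It thus suffices to prove the bound without the prefactor when $W=\{o\}$. (If $W$ is empty, add an isolated vertex $o$.)

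For $a\in\{0,1\}$, let $\mu^a$ be the law of $\eta=\omega_D$ given $\omega_A=a$ and $\omega_B=1$. Let $g_a(\eta)=q^{k(a,\eta,0)-k(a,\eta,1)}$, which is decreasing in $\eta$. Since $\mu(a,0)/\mu(a,1)=(\frac{1-p}p)^{|B|}\mu^a[g_a]$, Lemma~\ref{lem:chi}(iv) gives
\[
\chi_\mu(A,B)=\mu^0[g_0]\big/\mu^1[g_1]\,.
\]
Let $H$ be the set of vertices reached from $V(A)\setminus\{o\}$ by open paths in $D$ that avoid $o$. Let $D_H$ be the set of edges of $D$ incident to $H$. Under $\mu^1$, reveal $H$ and $\eta_{D_H}$; this reveals nothing about the other edges. The event $\cB$ says that $H\cap V(B)=\emptyset$. On this event every open edge leaving $H$ ends at $o$. Closing $A\cup D_H$ therefore changes no connection between vertices outside $H$, whatever the states of the other edges. In particular it changes neither the conditional law of $\eta_{D\setminus D_H}$ nor the value of $g$. So on $\cB$,
\[
\mu^1[g_1\mid H,\eta_{D_H}]=\mu^0[g_0\mid\eta_{D_H}=0]\geq\mu^0[g_0]\,,
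\]
by FKG, with $D_H$ treated as a fixed set in the middle term. Thus $\mu^1[g_1]\geq\mu^1(\cB)\,\mu^0[g_0]$.
\end{proof}

\subsection{The number of crossing clusters}
The exceptional vertices will be the clusters counted by $N(x,r)$, so we need all its exponential moments. For $q=1$, superexponential tails for such counts go back to Aizenman~\cite{Ai}.

\begin{lemma}\label{lem:N}
For every $\lambda>0$ there is $K=K(\lambda,q)$ such that, whenever $r\geq1$ and $U=U_{3r}(x)$ is in the bulk, $\pi[e^{\lambda N(x,r)}\mid\omega_{U^c}]\leq K$.
\end{lemma}

\begin{proof}
Reveal the clusters of $\hat\omega_U$ one at a time, each with all its incident edges in $U$, until $k$ of those counted by $N(x,r)$ have been found. Let $F$ be the set of revealed edges. In the wired graph, the open edges of $F$ share no vertex with $U\setminus F$ except for the wired boundary. Hence $\hat\pi_U(\cdot\mid\hat\omega_F)$ agrees on $U\setminus F$ with $\hat\pi_U(\cdot\mid\hat\omega_F=0)\preceq\hat\pi_U$. By~\eqref{eq:dom} and Theorem~\ref{thm:rsw}, there is a further such cluster with conditional probability at most $1-\theta$. Thus $\pi(N(x,r)\geq k\mid\omega_{U^c})\leq(1-\theta)^k$, which proves the lemma for $\lambda\leq\theta/2$.

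For general $\lambda$, fix an integer $M\geq5$ with $32\lambda/M\leq\theta/2$. If $r<M$ then $N(x,r)=O(M^2)$. Otherwise, tile $U_{2r}(x)$ by $4M^2$ boxes $U_{r/M}(y)$. A cluster counted by $N(x,r)$ contains a curve in $U_{2r}(x)$ of diameter at least $r$. This curve meets at least $M/2$ tiles, and contributes to $N(y,r/M)$ for each of them. Distinct clusters make distinct contributions, so
\[
N(x,r)\leq\frac2M\sum_yN(y,r/M)\,.
\]
The boxes $U_{3r/M}(y)$ lie in $U$ and form $16$ families of disjoint boxes. Fact~\ref{fact:holder} and the case $\lambda\leq\theta/2$ complete the proof.
\end{proof}

\subsection{Partly revealed rings}
A \emph{ring} of mesh $\rho\geq1$ is the outermost layer of a $k\times k$ array of half-open $\rho\times\rho$ squares, called \emph{tiles}, where $3\leq k\leq24$. The following is our main estimate.

\begin{proposition}\label{prop:ring}
For every $\lambda>0$ there is $K=K(\lambda,q)$ with the following property. Let $R$ be a ring in the bulk, and let $F$ be a union of some of its tiles. Let $A$ and $B$ be the sets of edges of $E\setminus R$ inside and outside the ring, and let $Y(\omega_F)$ be their cross-ratio under $\pi(\cdot\mid\omega_F)$. Then, for all $p$ and $\xi$,
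\[
\pi[Y^\lambda\mid\omega_{R^c}]\leq K\,.
\]
\end{proposition}

\begin{proof}
If $\rho<128$ then $Y\leq q^{2|A|}=O(1)$, so assume $\rho\geq128$.

\emph{Step 1: removing the boundary condition.} Add the links of $\xi$ to $B$. By Lemma~\ref{lem:chi}(ii), $Y$ is at most the resulting cross-ratio in the enlarged graph. The set $B$ is connected and is incident to every non-isolated boundary vertex. When it is open, opening the links therefore changes $k(\omega)$ by a constant. By Lemma~\ref{lem:chi}(iv), $Y(\omega_F)$ is thus at most its value for $\xi=0$. We bound that value using $\hat\omega$ on the planar graph $\hat G$. In the rest of the proof, ``open'' refers to $\hat\omega$.

\emph{Step 2: good points.} If $U=U_{3r}(x)\subset R$, call the point $x$ \emph{$r$-good} when
\[
\hat\pi_U\big(N(x,r)=0\mid\hat\omega_{F\cap U}\big)\geq\theta/2\,.
\]
This is a decreasing event of $\hat\omega_{F\cap U}$. The left side has mean at least $\theta$ under $\hat\pi_U$, so the event has $\hat\pi_U$-probability at least $\theta/2$. By~\eqref{eq:dom}, it also has probability at least $\theta/2$ under $\pi(\cdot\mid\omega_{U^c})$.

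Let $\sigma$ be the common side of two consecutive tiles. For $j\geq0$ put $r_j=2^{-j}\rho/16$, and fix a set $X_j$ of $2^j$ points in the middle half of $\sigma$, spaced $8r_j$ apart. The boxes $U_{3r_j}(x)$, $x\in X_j$, are disjoint and lie in $R$. Let $J=J_\sigma$ be the least $j$ such that $r_j<8$ or some point of $X_j$ is $r_j$-good. Then $r_J\geq4$, and
\begin{equation}\label{eq:J}
\pi(J>j\mid\omega_{R^c})\leq(1-\theta/2)^{2^j}\,.
\end{equation}
Let $x_\sigma$ be the first $r_J$-good point of $X_J$ if $r_J\geq8$, and the first point of $X_J$ otherwise. Call $U_{r_J}(x_\sigma)$ the \emph{gate} of $\sigma$. We call the gate good in the first case and small in the second. These choices depend only on $\omega_F$.

\emph{Step 3: a barrier.} Join each $x_\sigma$ by segments to the centers of its two tiles. This produces a closed polygon that separates the inside of the ring from the outside, and stays at distance at least $\rho/4$ from both. On a segment starting at $x_\sigma$, let $y_i$ be the point at distance $d_i=\frac\rho2(\frac34)^i$ from $x_\sigma$, for all $i\geq0$ with $d_i\geq r_J$. Call the boxes $U_{d_i/4}(y_i)$ \emph{chain boxes}. There are $O(J+1)$ of them, their radii are at least $1$, and together with the gate they cover the segment. By convexity $U_{d_i}(y_i)$ lies in the closure of the tile, so the tripled box $U_{3d_i/4}(y_i)$ lies in its interior. The points of this tripled box are at distance between $d_i/4$ and $7d_i/4$ from $x_\sigma$, so the tripled boxes form $O(1)$ disjoint families.

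Let $\Sigma_\sigma$ be the sum of $N(y_i,d_i/4)$ over those chain boxes of $\sigma$ that lie in $F$. Contract the open edges of $F$ and delete its closed edges. In the resulting graph, let $W$ consist of the images of the clusters counted by the sums $\Sigma_\sigma$, and of the vertices within distance $1$ of small gates. Then $|W|\leq\sum_\sigma(\Sigma_\sigma+C)$.

Consider the event that $N(y,r)=0$ whenever $U_r(y)$ is a good gate or a chain box outside $F$. Condition on $\omega_F$ and on $A\cup B$ being open. By~\eqref{eq:dom}, each of these decreasing requirements has probability at least $\theta/2$. By FKG, they hold together with probability at least $\exp(-C\sum_\sigma(J_\sigma+1))$.

This event implies the event $\cB$ of Lemma~\ref{lem:barrier}. Indeed, an open path in $R$ from $V(A)$ to $V(B)$ crosses the polygon, so it meets a gate or a chain box $U_r(y)$. Its endpoints lie outside $U_{2r}(y)$, because $U_{3r}(y)\subset R$. It therefore passes through a cluster counted by $N(y,r)$. The box must then be a small gate or a chain box in $F$, and in both cases the path visits $W$. Lemma~\ref{lem:barrier} yields
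\[
\log Y\leq C\sum_\sigma(1+J_\sigma+\Sigma_\sigma)\,.
\]

\emph{Step 4: moments.} There are fewer than $100$ sides $\sigma$. By H\"older's inequality, it suffices to bound every exponential moment of $J_\sigma+\Sigma_\sigma$ for one of them. For fixed $j$ and $x\in X_j$, let $\Sigma(x,j)$ be the sum that would be used if $(x_\sigma,J_\sigma)=(x,j)$. Lemma~\ref{lem:N} and Fact~\ref{fact:holder} give $\pi[e^{2\lambda\Sigma(x,j)}\mid\omega_{R^c}]\leq e^{2C_\lambda(j+1)}$. By Cauchy--Schwarz,
\[
\pi\big[e^{\lambda(J_\sigma+\Sigma_\sigma)}\mid\omega_{R^c}\big]\leq\sum_{j\geq0}2^je^{\lambda j}e^{C_\lambda(j+1)}\,\pi(J_\sigma\geq j\mid\omega_{R^c})^{1/2}\,.
\]
By~\eqref{eq:J}, this is bounded in terms of $\lambda$ and $q$.
\end{proof}

\subsection{Corridors that reach the boundary}\label{sub:cells}
A \emph{dyadic square} is a set $Q=[i\ell,(i+1)\ell)\times[j\ell,(j+1)\ell)$ with $i,j\in\Z$ and side $\ell=\ell(Q)\in\{1,2,4,\ldots\}$. Consider the dyadic squares that meet $\Lambda$ and have $\ell=1$ or $\dist(Q,\partial\Lambda)\geq2\ell$. The maximal ones among them are called \emph{cells}. They are disjoint and cover $\Lambda$. Writing $\delta(x)=\dist(x,\partial\Lambda)$, every $x$ in the closure of a cell $Q$ satisfies
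\begin{equation}\label{eq:whitney}
\delta(x)\leq6\ell(Q)\,,\qquad\text{and}\qquad\delta(x)\geq2\ell(Q)\quad\text{if }\ell(Q)>1\,.
\end{equation}
Say that two cells \emph{touch} if their closures meet. By~\eqref{eq:whitney}, each cell touches $O(1)$ others. The edges of a cell lie in its closure and form a connected graph.

The \emph{shadow} of a cell $Q$ is the set of boundary vertices within distance $7\ell(Q)$ of it. By~\eqref{eq:whitney}, shadows are nonempty, and the shadows of touching cells intersect. Each boundary vertex belongs to $O(\log n)$ shadows.

\begin{definition}
For $I\subset\partial\Lambda$, let $A_I$ be the union of the cells whose shadow is contained in $I$, and let $B_I$ be the union of those whose shadow is disjoint from $I$. The remaining cells form the \emph{corridor} $D_I$. Let $\arc(I)$ be the number of maximal boundary arcs that make up $I$, and let $\cut_\xi(I)$ be the number of classes of $\xi$ that meet both $I$ and its complement. Set
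\[
w_\xi(I)=\cut_\xi(I)+\arc(I)\log n\,.
\]
\end{definition}

No cell of $A_I$ touches a cell of $B_I$. Also,
\begin{equation}\label{eq:count}
D_I\text{ consists of }O(\arc(I)\log n)\text{ cells.}
\end{equation}
Indeed, two boundary vertices at distance $d$ are joined by a boundary arc of length at most $2d/\alpha$. A cell of $D_I$ of side $\ell$ is therefore within distance $O(\ell)$ of an endpoint of an arc of $I$. There are $O(1)$ such cells for each endpoint and each $\ell$.

\begin{proposition}\label{prop:corridor}
For all $p$, $\xi$ and $I\subset\partial\Lambda$, we have $\chi_\pi(A_I,B_I)\leq e^{Cw_\xi(I)}$.
\end{proposition}

\begin{proof}
Drop the subscript $I$ and put $m=w_\xi(I)$. We may assume that $A$ and $B$ both contain edges.

\emph{Step 1: removing the boundary condition.} Split every class of $\xi$ into its parts inside and outside $I$. By Lemma~\ref{lem:chi}(iii), this changes the cross-ratio by a factor of at most $q^{2m}$. Now add the links within $I$ to $A$, and the other links to $B$. By Lemma~\ref{lem:chi}(ii), it suffices to bound the cross-ratio of these two enlarged sets. They have no vertex in common.

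Let $a,b\in\{0,1\}$ be constant states of the two enlarged sets, and let $\eta\in\{0,1\}^D$. Let $s(a,\eta,b)$ be the amount by which the open links reduce the number of clusters. It depends on $\eta$ only through the partition of $\partial\Lambda$ induced by the open edges of $E$. Merging two classes of that partition changes it by at most one.

When $\eta=0$, only $O(m)$ clusters in $E$ meet both $\partial\Lambda$ and $V(D)$. This follows from~\eqref{eq:count}, since each of them is either a single vertex of $\partial\Lambda\cap V(D)$ or contains all the edges of a cell that touches $D$. Consequently
\[
s(a,\eta,b)=s(a,0,b)+O(m)=s(a,0,0)+s(0,0,b)+O(m)\,.
\]
By Lemma~\ref{lem:chi}(iv), deleting the links changes the cross-ratio by a factor $q^{O(m)}$. We may therefore take $\xi=0$ and work with $\hat\omega$ on $\hat G$.

\emph{Step 2: a barrier.} Let $W$ consist of the vertices of $\hat G$ within distance $1$ of a cell of $D$ of side less than $32$. If $\hat G$ is the dual graph, add its outer face to $W$. Tile each cell of $D$ of side $\ell\geq32$ by boxes $U_r(y)$ with $r=\ell/32$, and keep those for which $U_{3r}(y)\subset D$. Both $|W|$ and the number of kept boxes are $O(m)$. Given that $A\cup B$ is open, $N(y,r)=0$ for all kept boxes with probability at least $\theta^{O(m)}$, by Theorem~\ref{thm:rsw} and FKG. By Lemma~\ref{lem:barrier}, it remains to show that this event implies $\cB$.

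Suppose an open path in $D$ joins $V(A)$ to $V(B)$ and avoids $W$. Extend it by half an edge at each end, to a curve from the planar set $A$ to the planar set $B$. Some point $x$ of this curve has the same distance $d$ from both. The cells of $A$ and $B$ nearest to $x$ do not touch. Being dyadic, they are at distance at least the smaller of their sides. Hence $d>0$, and~\eqref{eq:whitney} gives $2d\geq(\delta(x)-d)/6$, that is, $d\geq\delta(x)/13$.

So $x$ lies in a cell of $D$. Its side $\ell$ is at least $32$, since the path avoids $W$. Then $d\geq2\ell/13>\ell/8$, so the box $U_r(y)$ of this cell that contains $x$ is kept. The path meets this box and leaves $U_{2r}(y)$. Thus $N(y,r)\geq1$, as required.
\end{proof}

\section{Dynamical tools}

\subsection{Sweeping}
The following is a version of the canonical path bound in terms of cut-width (see~\cite{Ma,BKMP}), in which the edges of a thick cut are averaged out. The cross-ratio enters only once, however many steps the sweep takes.

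\begin{lemma}\label{lem:sweep}
Let $\mu$ have full support on $\{0,1\}^S$. Let $\emptyset=A_0\subset\cdots\subset A_T=S$ and $S=B_0\supset\cdots\supset B_T=\emptyset$ satisfy $A_t\cap B_t=\emptyset$ and $\chi_\mu(A_t,B_t)\leq\chi$ for all $t$. Then, for every $f$,
\[
\Var_\mu(f)\leq2T\chi\sum_{t=1}^T\mu\big[\Var_\mu(f\mid\omega_{A_{t-1}\cup B_t})\big]\,.
\]
\end{lemma}

\begin{proof}
Let $f_t=\mu[f\mid\omega_{A_t\cup B_t}]$ and $g_t=\mu[f\mid\omega_{A_{t-1}\cup B_t}]$. For independent samples $\omega,\omega'$ from $\mu$,
\[
f(\omega)-f(\omega')=\sum_{t=1}^T\Big((f_{t-1}-g_t)(\omega'_{A_{t-1}},\omega_{B_{t-1}})+(g_t-f_t)(\omega'_{A_t},\omega_{B_t})\Big)\,.
\]
By Lemma~\ref{lem:chi}(i), the law of $(\omega'_{A_t},\omega_{B_t})$ is at most $\chi$ times the corresponding marginal of $\mu$. Cauchy--Schwarz thus gives
\[
2\Var_\mu(f)\leq2T\chi\sum_{t=1}^T\big(\mu[(f_{t-1}-g_t)^2]+\mu[(f_t-g_t)^2]\big)\,.
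\]
Both $f_{t-1}-g_t$ and $f_t-g_t$ are conditional expectations of $f-g_t$, so each has second moment at most $\mu[(f-g_t)^2]$.
\end{proof}

Taking $T=2$ and $\mu=\pi(\cdot\mid\omega_{S^c})$, we get for disjoint $A,B\subset S\subset E$ the two-block inequality
\begin{equation}\label{eq:two-block}
\Var_Sf\leq4\chi_\mu(A,B)\;\pi\big[\Var_{S\setminus A}f+\Var_{S\setminus B}f\mid\omega_{S^c}\big]\,.
\end{equation}

\subsection{Monotone annealing}

\begin{proposition}\label{prop:anneal}
Consider the FK model on a graph with $m$ edges, and let $K\geq1$. Suppose that for every $p\in(0,1)$,
\begin{equation}\label{eq:wpi}
\Var_\pi(f)\leq K\sqrt{\cE(f)}\qquad\text{for all }f:\{0,1\}^E\to[0,1]\,.
\end{equation}
Then $\tmix\leq CK^2m^6$ for every $p\in(0,1)$.
\end{proposition}

\begin{proof}
For $0\leq f\leq1$, the function $v(t)=\Var_\pi(P_tf)$ satisfies $v'\leq-2v^2/K^2$, so $v(t)\leq K^2/(2t)$. If $\nu\leq3\pi$ is a probability measure, then $\Var_\pi(\nu/\pi)\leq2$. Since $\nu[P_tf]-\pi[f]=\Cov_\pi(\nu/\pi,P_tf)$, we obtain
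\begin{equation}\label{eq:warm}
\|\nu P_t-\pi\|_\tv\leq K/\sqrt t\,.
\end{equation}

Index the measures by $\beta=\log\frac p{1-p}$, and let $\beta_0=\log(16qm)$. If $\beta\geq\beta_0$, an update opens the edge in all coupled chains with probability at least $1-\frac1{16m}$. If $\beta\leq-\beta_0$, it closes the edge in all of them with at least this probability. In both cases $\psi(t)\leq e^{-t}+\frac1{16m}$, so $\tmix\leq\log(8m)$. For the same reason, $\pi_{\beta_0}(1)$ and $\pi_{-\beta_0}(0)$ are at least $\frac{15}{16}$.

Now let $|\beta|<\beta_0$. Put $J=\lceil2m\beta_0\rceil$ and $\beta_j=\beta_0+j(\beta-\beta_0)/J$. Consecutive values differ by at most $1/m$, so $\pi_{\beta_{j-1}}\leq3\pi_{\beta_j}$. The point mass at $1$ is at most $3\pi_{\beta_0}$. Start from $1$ and run the dynamics for time $s$ at each of $\beta_0,\ldots,\beta_J$ in turn. By~\eqref{eq:warm} and the contraction of total variation, the law at time $t=(J+1)s$ is within $(J+1)K/\sqrt s$ of $\pi_\beta$.

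As $\beta_j\geq\beta$ for all $j$, this process dominates the chain $X^1$ run at $\beta$ throughout. Hence
\[
\P(X_t^1(e)=1)\leq\pi_\beta(\omega_e=1)+(J+1)K/\sqrt s\,.
\]
Starting from $0$ at $-\beta_0$ gives the corresponding lower bound for $X^0_t$. Thus $\psi(t)\leq2(J+1)K/\sqrt s$. Take $s=64m^2(J+1)^2K^2$ and apply~\eqref{eq:psi}.
\end{proof}

\section{Proof of main result}

We first prove a bound for an arbitrary boundary condition, and then deduce the results of the introduction from it.

\subsection{Mixing under general boundary conditions}

\begin{definition}
The \emph{width} $w(\xi)$ is the minimum of $\max_tw_\xi(\{v_1,\ldots,v_t\})$ over all enumerations $v_1,\ldots,v_T$ of the boundary vertices. Note that $w(\xi)\geq\log n$.
\end{definition}

\begin{theorem}\label{thm:width}
For all $p\in(0,1)$ and all $\xi$, the Glauber dynamics for $\pi^\xi_\Lambda$ has $\tmix\leq e^{Cw(\xi)}$.
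\end{theorem}

The multiscale part of the proof is contained in the next lemma, which we prove after the theorem.

\begin{lemma}\label{lem:cells}
If $M$ is a union of $m$ cells and $0\leq f\leq1$, then $\pi[\Var_Mf]\leq e^{C(m+\log n)}\sqrt{\cE(f)}$.
\end{lemma}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:width}}}]
Take an enumeration attaining $w(\xi)$, and let $I_t=\{v_1,\ldots,v_t\}$ for $0\leq t\leq T$, where $T\leq4n$. Apply Lemma~\ref{lem:sweep} to the sets $A_{I_t}$ and $B_{I_t}$. By Proposition~\ref{prop:corridor},
\[
\Var_\pi(f)\leq2Te^{Cw(\xi)}\sum_{t=1}^T\pi[\Var_{M_t}f]\,,\qquad M_t=E\setminus(A_{I_{t-1}}\cup B_{I_t})\,.
\]
A cell of $M_t$ either belongs to $D_{I_t}$ or has $v_t$ in its shadow. By~\eqref{eq:count}, $M_t$ thus consists of $O(w(\xi))$ cells. Lemma~\ref{lem:cells} now gives~\eqref{eq:wpi} for every $p$, with $K=e^{Cw(\xi)}$, and Proposition~\ref{prop:anneal} completes the proof.
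\end{proof}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:cells}}}]
For a dyadic square $Q$ of side $\ell\geq16$, let $Q^+$ be the concentric half-open square of side $3\ell/2$. For $\ell<16$, let $Q^+=Q$. To \emph{split} a set $S$ at $Q$ is to replace it by the two sets $S\setminus Q$ and $S\cap Q^+$. Let $Y_{S,Q}$ be four times the cross-ratio of $S\cap Q$ and $S\setminus Q^+$ under $\pi(\cdot\mid\omega_{S^c})$. If $Z\geq0$ depends only on $\omega_{S^c}$, then~\eqref{eq:two-block} gives
\begin{equation}\label{eq:split}
\pi[Z\Var_Sf]\leq\pi[ZY_{S,Q}\Var_{S\setminus Q}f]+\pi[ZY_{S,Q}\Var_{S\cap Q^+}f]\,.
\end{equation}
The new weight $ZY_{S,Q}$ again depends only on $\omega_{S^c}$, so this inequality can be iterated.

\emph{The recursion.} Given a set covered by a list of dyadic squares, split it at the first square $Q$. Then split the part outside $Q$ at the second square, and continue until nothing is left. Each piece $S\cap Q^+$ produced in this way is \emph{final} if $\ell(Q)<16$. Otherwise it is treated in the same manner, using the list of the $36$ dyadic squares of side $\ell(Q)/4$ that tile $Q^+$. We start from $M$ and the list of its cells.

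There are at most $m\cdot36^{\log_4n}\leq mn^3$ final pieces, and each is reached after at most $m+O(\log n)$ splits. For a final piece $S_*$, let $Z(S_*)$ be the product of the factors $Y_{S,Q}$ over those splits. By~\eqref{eq:split}, Cauchy--Schwarz and $\Var_{S_*}f\leq1$,
\[
\pi[\Var_Mf]\leq\sum_{S_*}\pi[Z(S_*)\Var_{S_*}f]\leq\sum_{S_*}\pi[Z(S_*)^2]^{1/2}\,\pi[\Var_{S_*}f]^{1/2}\,.
\]
A final piece has $O(1)$ edges. Separating them one at a time with~\eqref{eq:two-block} and Lemma~\ref{lem:chi}(iv) gives $\pi[\Var_{S_*}f]\leq C\cE(f)$. It remains to show that, for every nonempty final piece,
\begin{equation}\label{eq:Z}
\pi[Z(S_*)^2]\leq e^{C(m+\log n)}\,.
\end{equation}

\emph{A ring for each split.} Fix $S_*$ and a point $z\in S_*$. A split at a square of side less than $16$ has $Y_{S,Q}=O(1)$, by Lemma~\ref{lem:chi}(iv). So consider a split of $S$ at a square $Q$ of side $\ell\geq16$ on the way to $S_*$, and view $Q^+$ as a $24\times24$ array of dyadic tiles of side $\ell/16$.

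Each of these tiles is contained in $S$ or disjoint from it. In the initial list, this holds because $S$ is a union of cells, and by~\eqref{eq:whitney} every cell meeting $Q^+$ has side greater than $\ell/4$. In the later lists, $S$ is by induction a union of dyadic squares of side $\ell/4$. Moreover, $Q^+$ is in the bulk. Indeed, if $Q$ descends from the cell $Q_0$, then all of $Q^+$ lies within distance $(\frac14+\frac1{16}+\cdots)\ell(Q_0)=\ell(Q_0)/3$ of $Q_0$.

The set $Q^+\setminus Q$ consists of four concentric rings. The innermost and the outermost are at distance $\ell/8$, so one of them, $R$, is at distance at least $\ell/16$ from $z$. The set $F=R\setminus S$ is a union of tiles. Since $S\cap Q$ is inside $R$ and $S\setminus Q^+$ is outside it, Lemma~\ref{lem:chi}(ii) gives
\[
Y_{S,Q}\leq4Y(\omega_F)\,,
\]
where $Y$ is the variable of Proposition~\ref{prop:ring} for $R$ and $F$. It depends only on $\omega_R$.

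\emph{Overlap of the rings.} The chosen rings can be divided into $O(1)$ disjoint families. For the initial list, \eqref{eq:whitney} shows that each $Q^+$ meets only $O(1)$ of the others. Each later list, with squares of side $\ell$, tiles a square of side $6\ell$ that contains $z$. Its at most $36$ rings therefore lie in
\[
\{x:\ell/16\leq|x-z|\leq7\ell\}\,.
\]
The side $\ell$ drops by a factor of $4$ from one list to the next, so rings from lists at least four generations apart are disjoint. Fact~\ref{fact:holder} and Proposition~\ref{prop:ring} now give~\eqref{eq:Z}.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:box}}}]
For (i), enumerate the boundary in cyclic order, so that every initial segment is an arc. A class that lies in one side and is cut by this arc is a bridge over one of the two edges leaving the arc. Hence $w(\xi)\leq3b+\log n$, and Theorem~\ref{thm:width} applies.

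For (ii), planarity implies that the classes of $\xi$ do not cross. Form a graph from the boundary cycle by adding chords between consecutive members of each class. This graph is outerplanar and has degrees at most $4$. Every outerplanar graph has a set of at most two vertices whose removal leaves two parts with no edges between them, each containing at most $2/3$ of the vertices. List this set first, and then list the two parts one after the other, recursively. An edge leaving a given initial segment is incident to one of the $O(\log n)$ separating vertices along one branch of this recursion. Every initial segment therefore consists of $O(\log n)$ arcs and cuts $O(\log n)$ classes. Thus $w(\xi)=O(\log^2n)$.
\end{proof}

\subsection{Mixing on the torus}
For an integer $L\geq1$ and an edge $e$ at the origin, let
\[
\Delta_p(L)=\pi^1_{U_L(0)}(\omega_e=1)-\pi^0_{U_L(0)}(\omega_e=1)\,.
\]
This is the mixing rate of~\cite{DM}. The next lemma is a standard consequence of RSW and sharp threshold estimates; we include the argument for completeness.

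\begin{lemma}\label{lem:length}
For $p\neq p_c$ there is $2\leq L_0\leq C|p-p_c|^{-C}$ such that $\Delta_p(L)\leq e^{-L/L_0}$ for all $L\geq L_0$.
\end{lemma}

\begin{proof}
By duality, assume $p<p_c$. Let $r\geq10$, let $f$ be the indicator of $\{N(x,r)\geq1\}$, and let $u(p)$ be its mean under $\pi^1_{U_{3r}(x)}$. By~\cite[Theorem 1.1]{DRT}, for any decision tree determining the increasing function $f$, we have $\Var(f)\leq\sum_e\delta_e\Cov(f,\omega_e)$. Here $\delta_e$ is the probability that the tree reveals $e$.

Use the tree that reveals the edges meeting $\partial U_s(x)$, and then the clusters of their endpoints within $U_{2r+1}(x)$, where $s\in[r,2r]$. Theorem~\ref{thm:rsw}, applied at the radii $4^i$ from the largest down, shows that an edge at distance $d$ from $\partial U_s(x)$ is revealed with probability at most $C(1+d)^{-c}$. The average of $\delta_e$ over $s$ is thus at most $Cr^{-c}$. Since $u'\geq\sum_e\Cov(f,\omega_e)$ and $1-u\geq\theta$, we get $u'\geq cr^cu$ on $(0,p_c]$. Hence $u(p)\leq\exp(-cr^c(p_c-p))$.

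For any fixed $\varepsilon>0$, we therefore have $u(p)\leq\varepsilon$ for all $x$, at some $r\leq C|p-p_c|^{-C}$. Tile the plane by boxes $U_r(y)$, and let $L\geq Cr$. An open path from $e$ to $\partial U_L(0)$ yields a sequence of $k\geq cL/r$ distinct tiles, starting at the origin, in which consecutive tiles touch, and each has $U_{3r}(y)\subset U_L(0)$ and $N(y,r)\geq1$. At least $k/16$ of the tripled tiles are disjoint. So the $\pi^1_{U_L(0)}$-probability of such a path is at most $C8^k\varepsilon^{k/16}$, which is at most $Ce^{-k}$ for small $\varepsilon$. Finally, this probability bounds $\Delta_p(L)$, because off the cluster of the boundary the measure is dominated by $\pi^0_{U_L(0)}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:torus}}}]
For the periodic boundary condition, list the pairs $(i,0),(i,n)$ for $i=0,\ldots,n$, and then the pairs $(0,j),(n,j)$ for $j=1,\ldots,n-1$. Every initial segment consists of $O(1)$ arcs and cuts at most two classes. So $w(\xi)=O(\log n)$, and Theorem~\ref{thm:width} gives
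\begin{equation}\label{eq:poly}
\tmix\leq n^C\qquad\text{for all }p\in(0,1)\,.
\end{equation}
It remains to show that $\tmix\leq L_0^C\log n$ for $p\neq p_c$, with $L_0$ as in Lemma~\ref{lem:length}.

We first derive the recursion of~\cite{MO,GS}: for all integers $L\geq1$,
\begin{equation}\label{eq:MO}
\psi(2t)\leq12L^2\psi(t)^2+\Delta_p(L)\,.
\end{equation}
If $L\geq n/2$, this follows from $\psi(2t)\leq|E|\psi(t)^2$. Otherwise, let $U$ be the box of radius $L$ around an endpoint of an edge $e$. It has at most $12L^2$ edges. The probability that $X^1$ and $X^0$ disagree somewhere in $U$ at time $t$, and at $e$ at time $2t$, is therefore at most $12L^2\psi(t)^2$.

If they agree on $U$ at time $t$, then they equal there the state $\eta\sim\pi$ of a coupled stationary chain. The conditional probability of disagreeing at $e$ at time $2t$ is then at most $h^1(\eta)-h^0(\eta)$. Here $h^i(\eta)$ is the probability that $e$ is open after time $t$ for the dynamics on $U$ with boundary condition $i$, started from $\eta_U$. The functions $h^1\geq h^0$ are increasing, so $\pi[h^1-h^0]\leq\pi^1_U[h^1]-\pi^0_U[h^0]=\Delta_p(L)$. This proves~\eqref{eq:MO}.

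Choose $2\leq\gamma=O(\log L_0)$ with $e^\gamma\geq1000L_0^2\gamma^2$, and let $L_1=\lceil4\gamma L_0\rceil$. If $L_1\geq n/2$, then~\eqref{eq:poly} suffices. Otherwise, compare $X^1$ and $X^0$ with the wired and free dynamics on a box of radius $L_1$. By Theorem~\ref{thm:box}(i), these are within $e^{-4\gamma}$ of equilibrium at some time $t_0\leq L_0^C$. Hence $\psi(t_0)\leq\Delta_p(L_1)+2e^{-4\gamma}\leq e^{-3\gamma}$.

Let $u_k=-\log\psi(2^kt_0)$. When $u_k\geq1$, taking $L=\lceil2L_0u_k\rceil$ in~\eqref{eq:MO} gives
\[
u_{k+1}\geq2u_k-\log(109L_0^2u_k^2)\,,
\]
and the right side is increasing in $u_k$. The sequence $v_k=2^k+\gamma(k+2)$ satisfies $v_k\leq3\gamma2^k$, and so
\[
2v_k-v_{k+1}=\gamma(k+1)\geq\log(109L_0^2v_k^2)\,.
\]
As $u_0\geq3\gamma\geq v_0$, induction gives $u_k\geq v_k\geq2^k$. By~\eqref{eq:psi}, $\tmix\leq2t_0\log(8n^2)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary~\ref{cor:power}}}]
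The upper bound is~\eqref{eq:poly}. For the lower bound, let $n$ be large. Take the ring of a $3\times3$ array of mesh $\lfloor n/8\rfloor$ at the center of $\Lambda$, and let $A$ and $B$ be the edges inside and outside it. Proposition~\ref{prop:ring} with $F=\emptyset$ gives $\chi_\pi(A,B)\leq C$. By Lemma~\ref{lem:chi}(i), the function
\[
g(\omega_A)=\frac{\pi(\omega_A\mid\omega_B=1)-\pi(\omega_A\mid\omega_B=0)}{\pi(\omega_A)}
\]
is bounded by $C$ in absolute value. Let $f=\sum_{e\in A}\omega_e$. By monotonicity in the domain,
\[
\Cov_\pi(f,g)=\pi[f\mid\omega_B=1]-\pi[f\mid\omega_B=0]\geq|A|\,\Delta_{p_c}(n)\,.
\]
Thus $\Var_\pi(f)\geq c|A|^2\Delta_{p_c}(n)^2$, while $\cE(f)\leq|A|$. By~\eqref{eq:test},
\[
\tmix\geq c\,n^2\Delta_{p_c}(n)^2\,.
\]
By~\cite[Theorem 1.1]{Pei} for $q<4$, and by~\cite{CDH} for $q=4$, we have $\Delta_{p_c}(n)=n^{-\iota+o(1)}$ with $\iota=\frac{3\pi}{2\arccos(-\sqrt q/2)}-1$. Since $2-2\iota=z_0$, the corollary follows.
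\end{proof}

\end{document}
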